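\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
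\title[Large planar shocks for three-dimensional relaxed CNS]{Stability and instability of large-amplitude planar viscous shock waves for three-dimensional relaxed compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guan and Hu proved that weak planar viscous shocks of the relaxed compressible Navier-Stokes equations on $\R\times\mathbb T^2$ are stable. We treat shocks of large amplitude. Under planar perturbations, every shock is stable in their whole range of relaxation times. Under three-dimensional perturbations, and for small relaxation time, all sufficiently strong shocks with a given left state are stable, and all shocks are stable if the left density is below a fixed constant. The perturbations need only be small in $H^3$. The estimates are uniform in the relaxation time, so the results also hold for the classical Navier-Stokes equations. In the opposite direction, for every positive relaxation time we find smooth monotone profiles that are nonlinearly unstable.
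\end{abstract}
\maketitle

\section{Introduction}
The three-dimensional isentropic compressible Navier-Stokes equations with a Maxwell-type law for the stress, as in \cite{Yong,Fre}, read
\begin{equation}\label{sys}
\begin{cases}
\rho_t+\ddiv(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla p=\ddiv\Pi,\\
\tau\rho(\Pi_t+u\cdot\nabla\Pi)+\Pi=\bS\nabla u,
\end{cases}
\qquad x\in\Omega=\R\times(\R/\mathbb Z)^2 .
\end{equation}
Here $v=1/\rho$, $p(v)=v^{-\gamma}$ with $\gamma>1$, and
\[
\bS A=\mu\Big(A+A^T-\tfrac23(\tr A)\mathrm I_3\Big)+\lambda(\tr A)\mathrm I_3,\qquad \mu,\lambda>0,\qquad \nu:=\tfrac43\mu+\lambda .
\]
The symmetric tensor $\Pi$ is $\Pi_1+\Pi_2\mathrm I_3$ in the notation of \cite{GH}. The choice $\tau=0$ gives the classical equations.

A 2-shock with speed $\sigma$ joins states with $v_-<v_+$ and $u_\pm=(\sigma-\sigma_*v_\pm)e_1$. We use the notation
\[
\sigma_*=\sqrt{\frac{p(v_-)-p(v_+)}{v_+-v_-}},\qquad h(v)=\sigma_*^2(v_--v)+p(v_-)-p(v),\qquad \tau_c=\frac{\nu}{|h'(v_+)|}.
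\]
The function $h$ is concave, with simple zeros at $v_\pm$. For $0\le\tau<\tau_c$, the shock has a smooth profile depending on $x_1-\sigma t$:
\begin{equation}\label{prof}
(v^s)'=\frac{h(v^s)}{\sigma_*(\nu+\tau h'(v^s))},\qquad u^s=(\sigma-\sigma_*v^s)e_1,\qquad \Pi^s=-\frac{h(v^s)}{\nu}\,\bS(e_1\otimes e_1).
\end{equation}
We fix $v^s(0)=(v_-+v_+)/2$, and measure the compression in the profile by
\[
\Lambda(\tau)=\sup\rho^s|(u_1^s)'|=\max_{[v_-,v_+]}\frac{h(v)}{v(\nu+\tau h'(v))}.
\]

When $\tau=0$, the one-dimensional theory starts with Matsumura and Nishihara \cite{MN} and Goodman \cite{Go}. Vasseur and Yao \cite{VY} and He and Huang \cite{HH} used an effective velocity to reach arbitrary amplitude for perturbations of zero mass. One-dimensional spectral stability in the strong-shock limit is studied in \cite{HLaZ} and, for the ideal gas, in \cite{Hum}. In three dimensions, weak shocks are stable by Wang and Wang \cite{WW} on $\R\times\mathbb T^2$, and by Huang and Xu \cite{HX} for the Navier-Stokes-Fourier system on $\R^3$. For large shocks in several dimensions, the results known to us either assume a spectral condition \cite{Z1} or check it numerically \cite{HLZ}.

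When $\tau>0$, weak one-dimensional waves are treated in \cite{HW,GH1}. Mascia and Zumbrun \cite{MZ} handle large one-dimensional relaxation shocks under a spectral assumption, and Zumbrun \cite{Z2} studies the turning points that appear in several dimensions. The work closest to ours is that of Guan and Hu \cite{GH}. By $a$-contraction with shifts, they proved that \eqref{prof} is stable in $H^3(\Omega)$, uniformly in $\tau$, provided that $v_+-v_-$ is small, $\tau\le1$, and
\begin{equation}\label{sccs}
2\tau\max_{[v_-,v_+]}|h'|\le\nu .
\end{equation}

This paper concerns shocks that are not weak. For the transverse mean of the solution, we find three quantities that vanish on every translate of the profile and obey a dissipative energy identity at any amplitude. They are flux variables for a relaxed version of the effective velocity of \cite{VY,HH}, and they take the place of antiderivatives. For the other Fourier modes and for high derivatives, we combine Goodman weights with Kawashima compensators, following \cite{Go,SK,MZ}. For strong shocks we pass to the limit $v_+/v_-\to\infty$ in the transverse eigenvalue problem, using the effective viscous flux \cite{Hoff}. Two limit problems arise. We exclude eigenvalues in one by an $L^1$ contraction, and in the other by an explicit dispersion relation.

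Our main result is the following.

\begin{theorem}\label{th1}
For each $M\ge1$ there are $\delta_*\in(0,\frac13)$ and $R_*>1$, depending only on $\gamma$, $\lambda/\mu$ and $M$, with the following property. Consider a 2-shock and $0<\bar\tau<\tau_c$, and assume one of the following.
\begin{itemize}
\item[(A)] The initial data depend only on $x_1$, and $\bar\tau\Lambda(\bar\tau)<\frac13$.
\item[(B)] $v_+\le Mv_-$, $\bar\tau\sigma_*^2\le M\nu$, and $(\tau+\nu^{-1})\Lambda(\tau)\le\delta_*$ for $0<\tau\le\bar\tau$.
\item[(C)] $v_+\ge R_*v_-$, $p(v_-)\le M\nu^2v_-$, and $\bar\tau$ is small enough in terms of $\gamma,\mu,\lambda,v_\pm$.
\end{itemize}
Then there are $\eps_0,C_0>0$, independent of $\tau\in(0,\bar\tau]$, such that if
\[
E_0:=\|(v_0-v^s,u_0-u^s,\sqrt\tau(\Pi_0-\Pi^s))\|_{H^3}\le\eps_0,
\]
then \eqref{sys} has a unique global solution with data $(v_0,u_0,\Pi_0)$. There is a $C^1$ shift $X$, with $|X(0)|\le C_0E_0$, such that
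\[
w=(v,u)-(v^s,u^s)(x_1-\sigma t-X(t)),\qquad Q=\Pi-\Pi^s(x_1-\sigma t-X(t))
\]
belong to $C([0,\infty);H^3)$ and satisfy
\begin{gather}
\sup_{t\ge0}\|(w,\sqrt\tau Q)\|_{H^3}^2+\int_0^\infty\big(\|\nabla w\|_{H^2}^2+\|Q\|_{H^3}^2+|\dot X|^2\big)\dif t\le C_0E_0^2,\label{main}\\
\lim_{t\to\infty}\big(\|(w,\sqrt\tau Q)\|_{L^\infty}+|\dot X|\big)=0.\label{decay}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor}
Fix any $\gamma>1$ and $\mu,\lambda>0$. The conclusion of Theorem \ref{th1} holds:
\begin{itemize}
\item[(i)] for planar data, for every shock and the whole range \eqref{sccs};
\item[(ii)] for every $v_-$ and all sufficiently large $v_+$, with $\bar\tau>0$ depending on the shock;
\item[(iii)] for every $v_-\ge\underline v(\gamma,\mu,\lambda)$ and \emph{all} $v_+>v_-$, with $\bar\tau>0$ depending on the shock;
\item[(iv)] with $\bar\tau=1$, if $v_-$ is given and $v_+-v_-$ is small, or if $v_+/v_-$ is given and $v_-$ is large.
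\end{itemize}
\end{corollary}

The first case of (iv) is the regime of \cite{GH}. Since \eqref{main} is uniform in $\tau$, the classical system inherits these results.

\begin{theorem}\label{th2}
In the setting of Theorem \ref{th1}, let $(v_0,u_0)$ be at $H^3$ distance less than $\eps_0$ from the profile with $\tau=0$, and let $\sqrt\tau\|\Pi_0^\tau\|_{H^3}\to0$. Along a sequence $\tau\to0$, the solutions $(v^\tau,u^\tau)$ converge in $C_{loc}([0,\infty);H^2_{loc})$ to a global solution of the classical Navier-Stokes equations. The limit satisfies \eqref{main} and \eqref{decay} with $\tau=0$ and $\Pi=\bS\nabla u$.
\end{theorem}

One would like to drop all restrictions and assert that every profile \eqref{prof} is stable. That statement is false.

\begin{theorem}\label{th3}
Let $0<\tau\sigma_*^2<\nu$, so that $\tau<\tau_c$. Define $v_*$ by $(\gamma-1)|p'(v_*)|=2(\nu/\tau-\sigma_*^2)$, and suppose that
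\begin{equation}\label{unst}
\tau h(v_*)>\nu v_* .
\end{equation}
Then for all $\epsilon,L>0$ there are smooth data with $E_0\le\epsilon$ whose solution exists on some interval $[0,T]$ and satisfies $\|\partial_{x_2}^3v(T)\|_{L^2}\ge L$. In particular, \eqref{main} fails for every choice of shift.
\end{theorem}

Fix $\gamma,\mu,\lambda,\tau$ and $\sigma_*<\sqrt{\nu/\tau}$, and let $v_-\to0$. Then $v_*$ is fixed and $h(v_*)\to\infty$, so unstable profiles exist for every $\tau>0$. A concrete instance of \eqref{unst} is $\gamma=2$, $v_+=7v_-$, $\tau\sigma_*^2=2\nu/3$. Here $\Lambda/\nu\to0$ as $v_-\to\infty$, so the restriction on $\tau\Lambda$ in (B) cannot be omitted.

We do not settle intermediate amplitudes for a general left state. For small $\bar\tau$, our proof reduces that case to the spectral condition (S) of Section \ref{s:nz}, which concerns only the classical system. Also, our $\eps_0$ depends on the shock, whereas in \cite{GH} it is uniform over weak shocks.

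Section 2 describes the profile and the shift. Section 3 derives Theorem \ref{th1} from an a priori estimate, which is proved in Section 4. Sections 5 and 6 prove Theorems \ref{th2} and \ref{th3}.

\textbf{Notations:} $\|\cdot\|$ is the $L^2$ norm, $x'=(x_2,x_3)$, and $A:B=\sum a_{ij}b_{ij}$. We write $f^0$ for the mean of $f$ in $x'$, and $f^{\neq}=f-f^0$. The map $\bS$ is positive definite on symmetric matrices, with inverse $\bS^{-1}$. Unless stated otherwise, $C$ may depend on $\gamma,\mu,\lambda,v_\pm,\bar\tau$, but not on $\tau$, on time or on the solution.

\section{Preliminaries}
\subsection{Planar viscous shock wave}
We replace $t$, $x$, $v$, $u$, $(p,\Pi)$, $\tau$ and $(\mu,\lambda)$ by
\[
\frac{\sigma_*^2v_-}{\nu}t,\quad -\frac{\sigma_*}{\nu}(x-\sigma te_1),\quad \frac v{v_-},\quad -\frac{u-\sigma e_1}{\sigma_*v_-},\quad \frac{(p,\Pi)}{\sigma_*^2v_-},\quad \frac{\tau\sigma_*^2}\nu,\quad \frac{(\mu,\lambda)}\nu .
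\]
System \eqref{sys} keeps its form, with $p$ a multiple of $v^{-\gamma}$. The transverse period becomes $\ell=\sigma_*/\nu$, and in the new units $\nu=\sigma_*=1$. Put $R=v_+/v_-$ and $c^2=-p'$, so that $h'=c^2-1$. The profile is now stationary:
\[
v=U(x_1),\qquad u=Ue_1,\qquad \Pi=\bar\Pi:=-h(U)\bS(e_1\otimes e_1),
\]
where $U$ decreases from $R$ to $1$. Set
\[
b=-U'/U,\qquad \bar b=\max b,\qquad \kappa=h(U)/U,\qquad D=1+\tau h'(U).
\]
Then
\begin{equation}\label{ids}
\kappa=bD,\qquad \kappa'=-b(h'(U)-\kappa),\qquad (c^2(U))'=(\gamma+1)b\,c^2(U).
\end{equation}
The numbers $\tau\bar b$ and $\ell^2\bar b$ equal $\tau\Lambda$ and $\Lambda/\nu$ in the original units. The first is increasing in $\tau$.

\begin{lemma}\label{lprof}
Uniformly for $0\le\tau\le\bar\tau<\tau_c$,
\[
C^{-1}\le D\le C,\qquad C^{-1}e^{-C|x_1|}\le b\le Ce^{-|x_1|/C},\qquad |U^{(j)}|+|\bar\Pi^{(j-1)}|\le C_jb\quad(j\ge1),
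\]
and $U-U|_{\tau=0}\to0$ in every $H^j$ as $\tau\to0$. If $\tau\bar b<\frac13$, then
\begin{equation}\label{third}
\tau\kappa<\tfrac12,\qquad b\le1+\kappa .
\end{equation}
In the original units, \eqref{sccs} implies $\Lambda(\tau)\le h'(v_-)/(2\nu)$, and hence $\tau\Lambda(\tau)\le\frac14$.
\end{lemma}
\begin{proof}
The first assertions follow from $U'=-h(U)/D$, because the zeros of $h$ are simple. At the maximum of $\kappa$ we have $h'=\kappa$, so $\tau\kappa=\tau b(1+\tau\kappa)$ and $\tau\kappa<\frac12$. Since $h'>-1$, we also have $b=\kappa-\tau bh'\le\kappa+1$.

Finally, $c^2(v)\le c^2(1)v^{-2}$ for $v\ge1$. With $r=1/v$ this gives
\[
h(v)/v\le(c^2(1)r-1)(1-r)\le\frac{(c^2(1)-1)^2}{4c^2(1)}\le\frac{h'(1)}4,
\]
while \eqref{sccs} gives $D\ge\frac12$.
\end{proof}

In all three cases of Theorem \ref{th1} we may therefore use \eqref{third}.

\subsection{Construction of shift}
Fix a nonzero $\chi\in C_c^\infty(\R)$ with $\chi\ge0$. Since $\int\chi U'<0$, the implicit function theorem gives a $C^1$ function $X$ such that
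\[
(\phi,\psi,Q)(t,x):=(v,u,\Pi)(t,x+X(t)e_1)-(U,Ue_1,\bar\Pi)(x_1)
\]
satisfies
\begin{equation}\label{phase}
\int\chi(x_1)\phi\,\dif x=0.
\end{equation}
The shift exists as long as the perturbation stays small, and $|X(0)|\le CE_0$. We work in the shifted frame and put
\[
w=(\phi,\psi),\qquad \tilde u=u-\dot Xe_1,\qquad \cL=\rho(\partial_t+\tilde u\cdot\nabla),\qquad F=\rho(\psi_1-\phi-\dot X).
\]
Then $\int\cL f=\frac{\dif}{\dif t}\int\rho f$, and $\cL g=(1+F)g'$ if $g=g(x_1)$. The perturbation solves
\begin{equation}\label{pert}
\begin{cases}
\cL\phi-\ddiv\psi=-FU',\\
\cL\psi+\nabla(p(v)-p(U))-\ddiv Q=-FU'e_1,\\
\tau\cL Q+Q-\bS\nabla\psi=-\tau F\bar\Pi'.
\end{cases}
\end{equation}
Differentiating \eqref{phase} gives
\[
\dot X\int\chi(U'+\partial_1\phi)=\int\chi\big(u\cdot\nabla\phi-v\ddiv\psi+(\psi_1-\phi)U'\big).
\]
Integrate by parts in $\chi u\cdot\nabla\phi$ and in $\chi U\ddiv\psi$. For $w$ small in $H^3$, we obtain
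\begin{equation}\label{shift}
|\dot X|^2\le C\cK\le C\|w\|_{L^\infty}^2,\qquad \cK:=\int b(\phi^2+\psi_1^2)\,\dif x .
\end{equation}

\section{Local solution and a priori estimates}
For $\tau>0$, the system in $(v,u,\Pi)$ is symmetric hyperbolic, with symmetrizer $\mathrm{diag}(c^2,\mathrm I_3,\tau\bS^{-1})$. The classical theory \cite{Kato,Majda} gives the following.

\begin{theorem}\label{local}
Let $\tau>0$. For each $H^3$ perturbation of the profile with $\inf v_0>0$, there is a unique local solution whose perturbation lies in $C([0,T];H^3)\cap C^1([0,T];H^2)$. As long as its $W^{1,\infty}$ norm and $1/v$ stay bounded, the solution continues, and the $L^2$ and $H^3$ norms of the perturbation grow by at most a factor $Ce^{Ct}$. Here $C$ depends on those bounds and on $\tau$.
\end{theorem}

Define
\[
\cN_j=\|(w,\sqrt\tau Q)\|_{H^j}^2,\qquad \cD_j=\cK+\|\nabla w\|_{H^{j-1}}^2+\|Q\|_{H^j}^2,
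\]
and write $\cN=\cN_3$, $\cD=\cD_3$ and $Y=\sup_{[0,T]}\cN+\int_0^T\cD\,\dif t$. For small $\cN$, \eqref{pert} and \eqref{shift} give
\begin{equation}\label{wt}
\|(w_t,\tau Q_t)\|_{H^2}^2\le C\cD .
\end{equation}

\begin{prop}\label{p1}
Under the hypotheses of Theorem \ref{th1}, there are $\eps_1,C>0$, independent of $T$ and $\tau$, such that $\sup_{[0,T]}\cN\le\eps_1^2$ implies $Y\le C\cN(0)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{th1}]
We have $\cN(0)\le CE_0^2$. For small $\eps_0$, Proposition \ref{p1} improves $\cN\le\eps_1^2$ to $\cN\le\eps_1^2/2$. By continuity and Theorem \ref{local}, the solution and the shift are global, and \eqref{main} follows using \eqref{shift}. By \eqref{wt}, the function $\|\nabla(w,\sqrt\tau Q)\|^2$ lies in $W^{1,1}(0,\infty)$, so it tends to zero. The inequality $\|g\|_{L^\infty}^2\le C\|\nabla g\|\|g\|_{H^2}$ on $\Omega$ and \eqref{shift} then give \eqref{decay}.
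\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from (A) and Lemma \ref{lprof}, and part (ii) from (C). In the original units, $\sigma_*^2$ and $\max|h'|$ are at most $\gamma v_-^{-\gamma-1}$, and $\max|h'|\to0$ as $v_+\to v_-$. So Lemma \ref{lprof} and (B) give (iv), uniformly for bounded $v_+/v_-$. For (iii), take $R_*$ for $M=1$. If $v_-$ is large, then (C) covers $v_+\ge R_*v_-$ and (iv) covers the remaining shocks.
\end{proof}

\section{Proof of Proposition \ref{p1}}
Let $\eps=\sup_{[0,T]}\cN^{1/2}$ be small. We call a quantity $\mathcal Z\ge0$ \emph{controlled} if, for every $\eta>0$,
\[
\mathcal Z\le C_\eta(\cN(0)+\eps Y)+\eta Y,
\]
with $C_\eta$ independent of $\tau$, $T$ and the solution. By Young's inequality, $\mathcal Z^\theta Y^{1-\theta}$ is then controlled for $0<\theta<1$. It suffices to prove that $Y$ is controlled: take $\eta=\frac14$, and then $\eps_1$ small. Computations at top order are justified by Friedrichs mollifiers.

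\subsection{Estimates for the transverse mean}
\begin{lemma}\label{lzero}
The quantity $\int_0^T\|\sqrt b\,(\phi^0,\psi_1^0)\|^2\dif t$ is controlled.
\end{lemma}
\begin{proof}
In this proof $x=x_1$, and $v,u,S,\phi,\psi,Q$ stand for $v^0,u_1^0,\Pi_{11}^0,\phi^0,\psi_1^0,Q_{11}^0$. We form $\rho=1/v$, $\cL$ and $F$ from these means. We write $\iint$ for $\int_0^t\!\int_\R$ with $t\le T$, and $\approx$ for equality up to $O(\eps Y)$.

\emph{Step 1. New variables.} Multiply \eqref{pert} by the specific volume and average in $x'$. This gives
\[
\cL v-u_x=f_1,\qquad \cL u+p(v)_x-S_x=f_2,\qquad \tau\cL S+S-u_x=f_3.
\]
Every term of $f_i$ is at least quadratic in the nonzero modes, contains a factor $w^{\neq}$, and has at most one derivative. By the Poincar\'e inequality in $x'$,
\[
\|f_i\|_{H^1}\le C\min\{\cD,\eps\sqrt\cD\}.
\]
Since $\int\cL g=\frac{\dif}{\dif t}\int\rho g+\int\rho f_1g$, we have $\iint\cL g\approx[\int\rho g]_0^t$ whenever $\|g\|_{L^1}\le C\cN$.

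Put $y=v-\tau S$ and
\[
q=u-v,\qquad G=q-h(v)-y_x,\qquad J=S-y_x .
\]
These vanish on the profile. With $\zeta=\phi-\tau Q$,
\begin{equation}\label{rel}
q=\psi-\phi,\qquad G=q-(h(v)-h(U))-\zeta_x,\qquad J=Q-\zeta_x .
\end{equation}
Hence $\|(q,G,\sqrt\tau J)\|_{H^2}^2\le C\cN$ and $\|(q_x,G_x,J,\zeta_x)\|_{H^1}^2+\int b(q^2+G^2)\le C\cD$.

Omit the $f_i$ for a moment. Then $\cL y=S$, and
\[
\cL y_x=S_x+\rho(v_xS-u_xy_x)=S_x+\mathcal Q,\qquad \mathcal Q:=\rho(u_xJ-Sq_x).
\]
It follows that
\[
\cL q=-(G-J)_x,\qquad \cL G=-c^2(v)q_x-\mathcal Q,\qquad \tau\cL J=q_x-J-\tau\mathcal Q .
\]
Moreover,
\[
|\mathcal Q+bJ-\kappa q_x|\le C(b|\phi|+|\psi_x|)|J|+C(b|\phi|+|Q|)|q_x| .
\]
Set $A=c^2(v)+\kappa$ and $B=1-\tau\kappa\in(\frac12,1]$. Restoring the $f_i$, we obtain
\begin{equation}\label{good}
\begin{cases}
\cL q+G_x-J_x=r_1,\\
\cL G+Aq_x-bJ=r_2,\\
\tau\cL J-Bq_x+(1-\tau b)J=r_3,
\end{cases}
\qquad \|r_i\|\le C\min\{\cD,\eps\sqrt\cD\}.
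\end{equation}
By \eqref{ids}, the function $\bar A=c^2(U)+\kappa$ satisfies
\begin{equation}\label{Ap}
\bar A'=b(\gamma c^2(U)+1+\kappa).
\end{equation}

\emph{Step 2. Cubic terms.} Let $a(x)$ be bounded with $|a'|\le Cb$, and let $\varphi\in\{q,G\}$. We claim that
\begin{equation}\label{cubic}
\iint a\varphi^2g_x\approx0\qquad\text{for }g\in\{q,G,\phi,\psi\}.
\end{equation}
Integration by parts gives $\iint a\varphi^2\varphi_x\approx0$ and $\iint a\cL(\varphi^3)\approx0$. If $\|f\|^2\le C\cD$, it also gives $\iint a\varphi^2f_x\approx0$. For such $f$ we have $\iint\varphi^2|\phi f|\approx0$ as well, because $\|\varphi\|_{L^\infty}^2\le\|\varphi\|\|\varphi_x\|$. Now multiply the first equation of \eqref{good} by $aq^2$, and the second by $aG^2/\bar A$. This proves \eqref{cubic} for $g=q,G$.

Since $h'(U)$ has nonzero limits at $\pm\infty$, we can write $a=a_1h'(U)+a_2$, with $a_1$ in the same class as $a$ and $|a_2|\le Cb$. By \eqref{rel},
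\[
h'(U)\phi_x=q_x-G_x-\zeta_{xx}+O(b|\phi|+|\phi\phi_x|).
\]
This proves \eqref{cubic} for $g=\phi$, and hence for $\psi=q+\phi$.

\emph{Step 3. The energy identity.} Multiply \eqref{good} by $q$, $G/A$ and $J/B$. The first-order terms add up to $(q(G-J))_x$, so
\[
\Big[\int\frac\rho2\Big(q^2+\frac{G^2}A+\frac{\tau J^2}B\Big)\Big]_0^t+\iint\Big\{\frac{\cL A}{2A^2}G^2-\frac bAGJ+\Big(\frac{1-\tau b}B+\frac{\tau\cL B}{2B^2}\Big)J^2\Big\}\approx0 .
\]
We have $\cL B=(1+F)B'$ and
\[
\frac{\cL A}{A^2}=\frac{\bar A'-p''(U)\psi_x}{\bar A^2}+O(\eps b+|\phi\psi_x|+|f_1|).
\]
By Step 2, we may replace $A,\cL A,\cL B$ in the braces by $\bar A,\bar A',B'$. From \eqref{ids},
\[
\tau B'=\tau b\big((1-2\tau b)D-B\big)\ge-\tau bB .
\]
So the coefficient of $J^2$ is at least $1-\frac32\tau b$. By \eqref{third},
\[
\frac b{\bar A}|GJ|\le\frac{b(1+\kappa)}{2\bar A^2}G^2+\frac12J^2 .
\]
In view of \eqref{Ap}, the expression in braces is therefore at least
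\[
\frac{\gamma c^2(U)}{2\bar A^2}\,bG^2+\frac{1-3\tau\bar b}2J^2 .
\]
Hence $\sup\|(q,G)\|^2+\iint(bG^2+J^2)\le C(\cN(0)+\eps Y)$.

\emph{Step 4. Control of $q$.} Integrate $\cL(qG)$ using \eqref{good}. By \eqref{cubic}, $\iint A_xq^2\approx\iint\bar A'q^2$. Therefore
\[
\frac12\iint\bar A'q^2\approx\Big[\int\rho qG\Big]_0^t+\iint(G_x-bq)J .
\]
The last integral is at most $C(Y\iint J^2)^{1/2}$, so $\iint bq^2$ is controlled.

\emph{Step 5. Control of $\phi$.} Let $\varrho=|q|+|G|+|J|+\phi^2$. From \eqref{rel} and $\phi=\zeta+\tau Q$,
\[
D\phi=\zeta+O(\varrho),\qquad \zeta_x+\frac{h'(U)}D\zeta=O(\varrho).
\]
The homogeneous equation is solved by $h(U)=-DU'$. On a bounded interval $I$ containing $\operatorname{supp}\chi$, it follows that $\phi$ is a multiple of $U'$ up to an $L^2(I)$ error of size $C_I\|\varrho\|_{L^2(I)}$. Condition \eqref{phase} bounds the multiple by the same quantity. Thus $\int_0^T\|\phi\|_{L^2(I)}^2$ is controlled for each $I$. Finally,
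\[
\int_{\R\setminus I}b\phi^2\le C\cD\int_{\R\setminus I}(1+|x|)b\le\eta\cD
\]
if $I$ is large. Since $\psi=q+\phi$, the lemma follows.
\end{proof}

\subsection{Damping inequalities}
Let $l>0$, and let $\bP$ be the Fourier projection onto frequencies of modulus at least $1/l$. In this subsection, $K$ denotes constants that depend only on $\gamma$, the rescaled $\mu$, and an upper bound $M$ for $R$, $\tau$ and $\bar bl$. By \eqref{third}, $\bar b\le K$.

Consider a solution, with $\Sigma$ symmetric, of
\begin{equation}\label{lin}
\begin{cases}
\cL\Phi-\ddiv\Psi=g_1,\\
\cL\Psi-\nabla(c^2(v)\Phi)-\ddiv\Sigma=g_2,\\
\tau\cL\Sigma+\Sigma-\bS\nabla\Psi=g_3,
\end{cases}
\qquad
\begin{aligned}
|g_1|+|g_2|&\le Kb|(\Phi,\Psi,\Sigma)|+\varrho,\\
|g_3|&\le Kb|(\Phi,\Psi,\tau\Sigma)|+\varrho .
\end{aligned}
\end{equation}
We also allow a finite family of such systems, with all norms taken over the family. Put $Z=\|(\Phi,\Psi,\Sigma)\|$, and let $E$ denote any term bounded by $C_l(\eps Z+\|\varrho\|)Z$.

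\begin{lemma}\label{ldamp}
There are quadratic functionals $\cE,\cI_1,\cI_2$, with $\cE$ equivalent to $\|(\Phi,\Psi,\sqrt\tau\Sigma)\|^2$ up to a factor $K$ and $|\cI_i|\le Kl\cE$, such that
\begin{align}
\dot\cE+\|\Sigma\|^2+\|\sqrt b\,\Phi\|^2&\le K\|\sqrt b\,\Psi\|^2+E,\label{H}\\
\dot\cI_1+\|\bP\Psi\|^2&\le K\big((l+\tau)\|\Sigma\|+l\|b(\Phi,\Psi)\|\big)Z+E,\label{P}\\
\dot\cI_2+\|\Phi\|^2&\le K\big(\|(\Psi,\Sigma)\|+l\|b\Phi\|+\|(1-\bP)\Phi\|\big)Z+E.\label{F}
\end{align}
Moreover, there is $\delta_*=\delta_*(\gamma,\mu,M)>0$ such that, if $\bar b(\tau+l^2)\le\delta_*$, then some $\tilde\cE$ equivalent to $\cE$ satisfies
\begin{equation}\label{damp}
\frac{\dif}{\dif t}\tilde\cE+C^{-1}Z^2\le E+C\|(1-\bP)(\Phi,\Psi)\|Z .
\end{equation}
\end{lemma}
\begin{proof}
The density $e=\frac12(c^2\Phi^2+|\Psi|^2+\tau\Sigma:\bS^{-1}\Sigma)$ satisfies
\begin{equation}\label{eid}
\cL e-\ddiv(c^2\Phi\Psi+\Sigma\Psi)+\Sigma:\bS^{-1}\Sigma=\tfrac12\Phi^2\cL c^2+c^2\Phi g_1+\Psi\cdot g_2+g_3:\bS^{-1}\Sigma .
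\end{equation}
Multiply by $U^\Gamma$, whose derivative is $-\Gamma bU^\Gamma$. With $K$ independent of $\Gamma$,
\[
\frac{\dif}{\dif t}\int\rho U^\Gamma e+\int U^\Gamma(\Sigma:\bS^{-1}\Sigma+\Gamma be)\le K\int U^\Gamma b\big(e+|(\Phi,\Psi)||\Sigma|+\Gamma|\Psi||(\Phi,\Sigma)|\big)+E .
\]
Since $b\le K$, the first two terms on the right are absorbed when $\Gamma$ is large. Young's inequality absorbs the third, at the cost of a multiple of $b|\Psi|^2$. This is \eqref{H}.

Let $\cR=\nabla(-\Delta)^{-1}\bP$. Then $\|\cR f\|\le l\|f\|$ and
\[
\|\cR(a\partial_jf)\|\le(\|a\|_{L^\infty}+l\|\nabla a\|_{L^\infty})\|f\| .
\]
Solving \eqref{lin} for $\Phi_t$ and $\Psi_t$, we find $\|\cL\cR(\Phi,\Psi)\|\le KZ+C_l(\eps Z+\|\varrho\|)$. Test the third equation with $\cR\Psi$ and the second with $\cR\Phi$, and move $\cL$ onto the test functions. Since
\[
\int\bS\nabla\Psi:\cR\Psi\ge\mu\|\bP\Psi\|^2,\qquad \int\nabla(c^2\Phi)\cdot\cR\Phi=\int c^2\Phi\,\bP\Phi,
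\]
we obtain \eqref{P} and \eqref{F}. The functionals $\cI_1$ and $\cI_2$ are multiples of $-\tau\int\rho\Sigma:\cR\Psi$ and $-\int\rho\Psi\cdot\cR\Phi$.

Now assume $\bar b(\tau+l^2)\le\delta_*$, so that $\bar bl\le K\sqrt{\delta_*}$. Let $\vartheta>0$ be small, and $\delta_*$ small in terms of $\vartheta$. Up to the right side of \eqref{damp}, Young's inequality gives
\[
\frac{\dif}{\dif t}(\cI_1+\vartheta\cI_2)+\frac12\|\Psi\|^2+\frac\vartheta4\|\Phi\|^2\le\big(K\vartheta+K_\vartheta(l^2+\tau)\big)\|\Sigma\|^2 .
\]
Multiply by $4K_1\bar b$, where $K_1$ is the constant in \eqref{H}, and add to \eqref{H}. Choosing first $\vartheta$ and then $\delta_*$ small gives \eqref{damp}.
\end{proof}

\subsection{Estimates for the nonzero modes}\label{s:nz}
Let $\bar\cL=U^{-1}\partial_t+\partial_1$. The linearization at the profile acts on $W=(\Phi,\Psi,\Sigma)$ by
\begin{equation}\label{LL}
\mathbb LW=\begin{pmatrix}
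\bar\cL\Phi-\ddiv\Psi-b(\Psi_1-\Phi)\\
\bar\cL\Psi-\nabla(c^2(U)\Phi)-\ddiv\Sigma-b(\Psi_1-\Phi)e_1\\
\tau\bar\cL\Sigma+\Sigma-\bS\nabla\Psi+\tau U^{-1}(\Psi_1-\Phi)\bar\Pi'
\end{pmatrix}.
\end{equation}
Lemma \ref{ldamp} applies to any $W$, with the profile as background, $\eps=0$ and $\varrho=2|\mathbb LW|$. Write $\mathbb L(z)$ for \eqref{LL} with $\partial_t$ replaced by $z$. We use the following condition on the classical system.
\begin{itemize}
\item[(S)] For $\tau=0$, $\re z\ge0$ and $k\in\frac{2\pi}\ell\mathbb Z^2\setminus\{0\}$, the equation $\mathbb L(z)(e^{ik\cdot x'}W(x_1))=0$ has no nonzero solution with $(\Phi,\Psi)\in H^1\times H^2$.
\end{itemize}
Lemma \ref{lstrong} below proves (S) in case (C). This is the only use of the assumption that the shock is strong.

\begin{lemma}\label{lres}
Assume {\rm(S)}. If $\tau>0$ is small, then $\|W\|\le C\|\mathbb L(z)W\|$ for $\re z\ge0$ and all $W\in H^1$ with $W^0=0$.
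\end{lemma}
\begin{proof}
Suppose not. By Parseval's identity, there are $\tau_n\to0$, $z_n$, and single modes $W_n$ with $k_n\ne0$, such that $\|W_n\|=1$ and $\mathbb L(z_n)W_n\to0$. Apply Lemma \ref{ldamp} to $\re(e^{z_nt}W_n)$ at $t=0$. Because $k_n\ne0$, each functional is a constant times $e^{2t\re z_n}$. Thus $\dot\cE\ge0$ and $|\dot\cI_i|\le Kl\dot\cE$.

Take $l=\ell$, so that $\bP W_n=W_n$. If $\sqrt b\,\Psi_n\to0$ along a subsequence, then \eqref{H}, \eqref{P} and \eqref{F} give in turn $\Sigma_n\to0$, $\Psi_n\to0$ and $\Phi_n\to0$. This is impossible, so $\|\sqrt b\,\Psi_n\|\ge C^{-1}$.

Next, \eqref{H} gives $\dot\cE\le C$, and \eqref{P} gives $\limsup\|\bP\Psi_n\|^2\le Cl$ for every $l\le\ell$. The second row of \eqref{LL} gives $\|z_n\Psi_n\|_{H^{-1}}\le C$. Therefore $k_n$ and $z_n$ are bounded, and $\Psi_n$ is precompact in $L^2_{loc}$. As $b$ decays, a weak limit of $W_n$ has $\Psi\ne0$, and it solves the problem with $\tau=0$. The equations give successively $\Psi\in H^1$, $\Phi\in H^1$ and $\Psi\in H^2$. This contradicts (S).
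\end{proof}

\begin{lemma}\label{lK}
The quantity $\int_0^T\cK\,\dif t$ is controlled.
\end{lemma}
\begin{proof}
Let $W=(w,Q)^{\neq}$, which vanishes in case (A). Multiply \eqref{pert} by $v$ and remove the mean. The linear terms containing $\dot X$ drop out, so $\|\mathbb LW\|\le C\eps\sqrt\cD$. By Lemma \ref{lzero}, it is enough to prove
\begin{equation}\label{nz}
\int_0^T\|W\|^2\dif t\le C\cN(0)+C\int_0^T\|\mathbb LW\|^2\dif t .
\end{equation}
In case (B), this is \eqref{damp} with $l=\ell$.

In case (C), the symmetric hyperbolic system $\mathbb LW=0$ defines a $C_0$ semigroup on $\{W\in L^2:W^0=0\}$, and $H^1$ is a core for its generator. A resolvent is unbounded near the boundary of its domain of definition. Hence Lemma \ref{lres} shows that $\mathbb L(z)^{-1}$ exists and is uniformly bounded for $\re z\ge0$. The Paley-Wiener theorem then gives \eqref{nz}, without $\cN(0)$, for functions that vanish at $t=0$.

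Apply this to $\min\{t,1\}W$. The additional terms are bounded by $C\int_0^{\min\{1,T\}}\|W\|^2$. By \eqref{H} and Gronwall's inequality, this is bounded by the right side of \eqref{nz}.
\end{proof}

\subsection{Relative entropy and dissipative estimates}
\begin{lemma}\label{llow}
The quantity $\sup\cN_2+\int_0^T\cD_2\,\dif t$ is controlled.
\end{lemma}
\begin{proof}
Let $\Upsilon=\int_U^v(p(U)-p(s))\dif s+\frac12|\psi|^2+\frac\tau2Q:\bS^{-1}Q$. By \eqref{pert},
\begin{align*}
\frac{\dif}{\dif t}\int\rho\Upsilon+\int Q:\bS^{-1}Q={}&-\int U'\big(p(v)-p(U)-p'(U)\phi\big)\\
&+\int F\big(p'(U)U'\phi-U'\psi_1-\tau\bar\Pi':\bS^{-1}Q\big).
\end{align*}
By \eqref{shift}, the right side is at most $C\cK+C\sqrt\cK\|Q\|$. So $\sup\cN_0+\int\|Q\|^2$ is controlled. By interpolation, so is $\sup\cN_2+\int\|Q\|_{H^2}^2$.

Test the third equation of \eqref{pert} with $\nabla\psi$, and the second with $v\nabla\phi$. Using \eqref{wt}, we get
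\begin{align*}
\mu\|\nabla\psi\|^2&\le\frac{\dif}{\dif t}\int\tau\rho Q:\nabla\psi+C(\|Q\|+\sqrt\cK)\sqrt\cD,\\
\int vc^2|\nabla\phi|^2&\le\frac{\dif}{\dif t}\int\psi\cdot\nabla\phi+C(\|\nabla\psi\|+\|\nabla Q\|+\sqrt\cK)\sqrt\cD .
\end{align*}
Thus $\int\|\nabla\psi\|^2$ is controlled, and then so is $\int\|\nabla\phi\|^2$. Interpolation completes the proof.
\end{proof}

\subsection{High-order energy estimates}
\begin{lemma}\label{lhigh}
The quantity $Y$ is controlled.
\end{lemma}
\begin{proof}
Multiply \eqref{pert} by $v$, apply $\partial^\alpha$ with $|\alpha|=3$, and multiply by $\rho$. The family $\partial^\alpha(\phi,\psi,Q)$ solves \eqref{lin} with
\[
\|\varrho\|\le C(\sqrt{\cD_2}+\eps\sqrt\cD).
\]
Indeed, a linear remainder with three derivatives on the perturbation has a coefficient bounded by $K(|U'|+|\bar\Pi'|)\le Kb$. In the third equation, such a term in $Q$ also carries a factor $\tau$. The other linear remainders have norm at most $C\sqrt{\cD_2}$. The system is linear in $Q$, so the usual commutator estimates bound the nonlinear remainders by $C\|w\|_{H^3}\sqrt\cD$.

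Also, $\|(1-\bP)\nabla^3w\|\le l^{-1}\|\nabla^2w\|$. So \eqref{damp} and Lemma \ref{llow} prove the assertion whenever $\bar b(\tau+l^2)\le\delta_*$ for a fixed $l$. In case (B), take $l=\ell$. For an arbitrary shock, a small $l$ works for all $\tau$ below some $\tau_1>0$. This settles case (C).

There remains case (A) with $\tau_1\le\tau\le\bar\tau$. The planar system splits into the following strictly hyperbolic blocks, with speeds $s_i=\tilde u_1+v\varsigma_i$:
\begin{itemize}
\item $(\phi,\psi_1,Q_{11})$, with $\varsigma_i=0,\pm\sqrt{c^2+1/\tau}$;
\item $(\psi_j,Q_{1j})$ for $j=2,3$, with $\varsigma_i=\pm\sqrt{\mu/\tau}$;
\item $Q_{jk}-(\bS(e_1\otimes e_1))_{jk}Q_{11}$ for $j,k\ge2$, with $\varsigma_i=0$.
\end{itemize}
In one block, let $y_i$ be the characteristic components of the second derivative of the unknown, and let $y_i'=\partial_1y_i$. Then $\|\partial_ty_i+s_iy_i'\|\le C\sqrt{\cD_2}$, and
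\[
\partial_ty_i'+s_i\partial_1y_i'=\sum_je_{ij}(x_1)y_j'+\varrho_i,\qquad \|\varrho_i\|\le C(\sqrt{\cD_2}+\eps\sqrt\cD).
\]
Let $\bar s_i$ be the speeds on the profile. For $a(x_1)\in W^{1,\infty}$,
\[
\frac{\dif}{\dif t}\int ay_iy_j'=\int a(\bar s_j-\bar s_i)y_i'y_j'+O(\sqrt{\cD_2\cD}+\eps\cD).
\]
So $|\int_0^t\!\int ay_i'y_j'|$ is controlled for $i\ne j$. It remains to find weights $g_i$, bounded above and below, such that
\begin{equation}\label{wts}
\tfrac12(g_i\bar s_i)'+g_ie_{ii}\le-C^{-1}.
\end{equation}

Every characteristic eigenvector has a nonzero stress component, and the eigenvectors are orthogonal for the symmetrizer. Hence relaxation contributes a term $-d_i\le-C^{-1}$ to $e_{ii}$. In the first block, $e_{ii}=-d_i+O(b)$. There $|\bar s_i|\ge C^{-1}$, because $c^2(U)+1/\tau-1=D/\tau$. So $g_i=U^{\Gamma\sgn\bar s_i}$ satisfies \eqref{wts} for large $\Gamma$. In the other blocks the eigenvectors are constant, $\bar s_i$ is a multiple of $U$, and $e_{ii}=-d_i-3\bar s_i'$. There $g_i=U^5$ satisfies \eqref{wts}. Testing with $g_iy_i'$ finishes the proof.
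\end{proof}

\subsection{Spectral stability of strong shocks}
The next lemma completes the proof of Proposition \ref{p1}.

\begin{lemma}\label{lstrong}
There is $R_*=R_*(\gamma,\lambda/\mu,M)$ such that {\rm(S)} holds if $R\ge R_*$ and, in the original units, $p(v_-)\le M\nu^2v_-$.
\end{lemma}
\begin{proof}
This proof uses different units. We keep the reflected shock frame, and scale so that $v_-=\nu=1$ and $p=v^{-\gamma}$. The period is then at most $\sqrt M$, and the mass flux $m$ satisfies $m^2=(1-R^{-\gamma})/(R-1)$.

Write $x=x_1$. The specific volume $V$ of the profile decreases from $R$ to $1$, and we take $V(0)=2$. Put $U=mV$, $\rho=1/V$, $p=V^{-\gamma}$ and $a=-U'$. The profile equation gives
\begin{equation}\label{sprof}
a+p+mU=1+m^2,\qquad Ua'=(mU-\gamma p)a,\qquad 0<a\le1-p,\qquad \int a\rho\,\dif x=m\ln R .
\end{equation}
Let $R\to\infty$. In the variable $y=x/m$, the function $V$ converges locally uniformly to the solution of $V_y=V^{-\gamma}-1$, and $V-1\le e^{-y/C}$ for $y\ge0$. By monotonicity, $\rho$ and $p$ tend to $\mathbf 1_{x>0}$ uniformly outside each neighborhood of $x=0$.

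Suppose that eigenfunctions exist along a sequence $R\to\infty$, with $\re z\ge0$ and $|k|\ge2\pi/\sqrt M$. Constants below are uniform along the sequence, and we pass to subsequences freely. In particular, either $z$ converges or $|z|\to\infty$.

\emph{Step 1. The equations.} Rotate the wave vector to $(k,0)$ with $k>0$. The third velocity component solves $\rho z\psi_3+m\psi_3'=\mu\Delta\psi_3$, so it vanishes. Let $\nabla=(\partial_x,ik)$ and $\nabla^\perp=(-ik,\partial_x)$. The relative density perturbation $s$ and the velocity $\psi=(\psi_1,\psi_2)$ solve
\begin{gather*}
(z+U\partial_x)s+\ddiv\psi+a\psi_1/U=0,\\
\rho z\psi+m\psi'-a(\rho\psi_1+ms)e_1+\nabla(\gamma ps-\ddiv\psi)=\mu\nabla^\perp\curl\psi .
\end{gather*}
At $-\infty$, a mode $e^{\kappa x}$ has $\kappa^2-k^2$ equal to $\rho\tilde z/\mu$ or to $\rho\tilde z^2/(\tilde z+\gamma p)$, where $\tilde z=z+U\kappa$. If $\re\kappa\ge0$, this gives $\re\kappa^2\ge k^2-\gamma R^{-\gamma-1}$, and so $\re\kappa\ge k/2>m$. Hence $e^{-mx}(s,\psi)\in H^1\times H^2$, and we rename this pair $(s,\psi)$. With $P=\gamma ps-\ddiv\psi$ and $\omega=\curl\psi$,
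\begin{gather}
(z+U\partial_x+mU+\gamma p)s=P-m\psi_1-a\psi_1/U,\label{tr}\\
\rho z\psi+\nabla P-\mu\nabla^\perp\omega=g,\qquad |g|\le C\big(m|\nabla\psi|+m(p+a)|s|+a\rho|\psi_1|\big).\label{mo}
\end{gather}

\emph{Step 2. Splitting off the layer.} Let $\cT$ be the inverse on $L^2$ of the operator in \eqref{tr}. Testing with $\bar s$ and $\rho^{1/2}\bar s$ and using \eqref{sprof}, we find
\begin{equation}\label{Tb}
\|\cT f\|\le2\|f\|,\qquad \|p\cT f\|\le\|\rho^{1/4}\cT f\|\le4\|\rho^{1/4}f\| .
\end{equation}
Write $s=a\xi/U+s^\sharp$ with $s^\sharp=\cT(P-m\psi_1)$. Then $\xi$ is the solution, bounded at $-\infty$, of
\begin{equation}\label{xi}
(z+U\partial_x+a+2mU)\xi=-\psi_1 .
\end{equation}
Since $a+2mU\ge\frac12$ for $x\le0$, and $U\ge m$,
\begin{equation}\label{xib}
|\xi|\le(2+\max\{y,0\})\|\psi_1\|_{L^\infty},\qquad \|a\xi\|_{L^\infty}\le C\|\psi_1\|_{L^\infty}.
\end{equation}
Define
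\[
\dif\varpi=\frac{a\rho^{3/4}}U\dif x=V^{-7/4}|\dif V|,\qquad \alpha=\int|\xi|\,\dif\varpi,\qquad \psi^\flat=\nabla\Delta^{-1}(p_x\xi),\qquad \psi^\sharp=\psi-\psi^\flat .
\]
Since $p_x=\gamma pa/U$, we have $\ddiv\psi^\sharp=\gamma ps^\sharp-P$, $\curl\psi^\sharp=\omega$ and $\|p_x\xi\|_{L^1}\le\gamma\alpha$. The kernel of $\Delta^{-1}$ is $-e^{-k|x|}/(2k)$, so
\[
\|\psi^\flat\|_{L^\infty}+k^{1/2}\|\psi^\flat\|+\|\nabla\psi^\flat\|_{L^1}\le C\alpha .
\]
Normalize the eigenfunction by
\begin{equation}\label{norm}
\alpha+k^{-1/2}(\|\nabla\psi^\sharp\|+\|P\|)=1 .
\end{equation}
Then $\|\psi\|_{L^\infty}+k^{1/2}\|\psi\|\le C$. By \eqref{sprof}, \eqref{Tb} and \eqref{xib}, $g$ is the sum of an $O(m\ln R)$ term in $L^1$ and an $O(mk^{1/2})$ term in $L^2$. Thus $\|(-\Delta)^{-1/2}g\|\to0$. Taking the divergence of \eqref{mo} gives
\begin{equation}\label{P0}
\|P-P_0\|\to0,\qquad P_0:=-z\Delta^{-1}\ddiv(\rho\psi),\qquad \|\nabla P_0\|\le|z|\|\psi\| .
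\end{equation}

\emph{Step 3. The pressure outside the layer.} Let $\beta=1$ for $x<0$, and $\beta=z/(z+\gamma)$ for $x>0$. We claim that
\begin{equation}\label{beta}
\|\ddiv\psi^\sharp+\beta P\|=o(k^{1/2}).
\end{equation}
By \eqref{Tb} and \eqref{P0}, it suffices to show $\|\gamma p\cT P_0-(1-\beta)P_0\|=o(k^{1/2})$.

Suppose $|z|\to\infty$, so that $\beta\to1$. Take a smooth cutoff $\chi_m$, equal to $1$ for $V\le m^{-1/2}$ and to $0$ for $V\ge2m^{-1/2}$, with $|U\chi_m'|\le C$. By \eqref{Tb}, $\|p\cT((1-\chi_m)P_0)\|\le Cm^{1/8}\|P_0\|$. The identity $z\cT f=f-\cT(U\partial_x+mU+\gamma p)f$ gives
\[
\|\cT(\chi_mP_0)\|\le C|z|^{-1}(\|P_0\|+\sqrt m\|P_0'\|)=o(k^{1/2}).
\]

Suppose instead that $z$ is bounded. Then $P_0$ is bounded in $H^1$, and hence in $L^\infty$. Since $pU\le m$,
\[
\Big|P_0-\cT^{-1}\frac{pP_0}{z+\gamma}\Big|\le C\big((1-p+m^2)|P_0|+m|P_0'|\big).
\]
Both $\rho^{1/4}(1-p)P_0$ and $(p^2-\mathbf 1_{x>0})P_0$ tend to $0$ in $L^2$. So \eqref{Tb} proves the claim.

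\emph{Step 4. Bounds on $z$ and $mk$.} Test \eqref{mo} with $\psi^\sharp$ and use \eqref{beta}:
\[
z\|\sqrt\rho\,\psi^\sharp\|^2+\int\bar\beta|P|^2+\mu\|\omega\|^2=-z\int\rho\psi^\flat\cdot\overline{\psi^\sharp}+o(k).
\]
Recall that $\|\nabla\psi^\sharp\|^2=\|\ddiv\psi^\sharp\|^2+\|\omega\|^2$. If $|z|\to\infty$, take moduli and use $\re z\ge0$. If $z$ is bounded, take real parts, use $\re\beta\ge|\beta|^2$, and bound $P$ by \eqref{P0}. In both cases,
\begin{equation}\label{out}
k^{-1/2}(\|\nabla\psi^\sharp\|+\|P\|)\le C\frac{1+|z|^{1/2}}k\,\alpha+o(1).
\end{equation}

Next, multiply \eqref{xi} by $\bar\xi/|\xi|$ and integrate against $\dif\varpi$. By \eqref{sprof}, the coefficient of $|\xi|$ becomes at least $\gamma p+mU+a/4\ge\frac14$. Hence $\alpha\le4\int|\psi_1|\dif\varpi$. The same argument applies to $\xi+\psi_1/z$, whose source is $z^{-1}(U\partial_x+a+2mU)\psi_1$. Since $\|a\rho^{3/4}\|^2\le2m$ and $\|a\rho^{3/4}/U\|^2\le1/m$, we obtain
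\begin{equation}\label{in}
\alpha\le C(mk)^{-1/2},\qquad |z|\alpha\le C(1+\sqrt{mk}).
\end{equation}

Suppose $|z|\to\infty$. If $|z|\ge k^2$, then \eqref{norm}, \eqref{out} and \eqref{in} give $1\le C|z|^{-1/2}$. If $|z|\le k^2$, they give $\alpha\ge C^{-1}$, then $mk\le C$, and then $|z|\le C$. Both are impossible. So $z$ converges, $\alpha\ge C^{-1}$, and $mk\to\varkappa\in[0,\infty)$.

\emph{Step 5. The limit inside the layer.} By \eqref{xi} and \eqref{xib}, $\xi$ converges locally uniformly in $y$. As a function of $V$, it is bounded by $C(1+\log_+\frac1{V-1})$. Dominated convergence therefore applies to integrals against $\dif\varpi$ and $\dif p$. In particular, the limit is not zero.

If $k\to\infty$, then $\psi^\sharp\to0$ uniformly, by \eqref{out}. If $k$ converges, then $\psi^\sharp$ is bounded in $H^1$. In either case $\psi_1^\sharp(my)$ tends to a constant $u_*$, which is $0$ when $k\to\infty$. We keep the same letters for the limits. Then $a=1-p=-V_y$, and
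\begin{equation}\label{inner}
(z+V\partial_y+a)\xi+u_*+\frac12\int\sgn(y-y')e^{-\varkappa|y-y'|}\xi(y')\,\dif p(y')=0 .
\end{equation}
Differentiation gives
\[
(z+V\partial_y)\xi_y=\frac\varkappa2\int e^{-\varkappa|y-y'|}\xi(y')\,\dif p(y').
\]
Since $V\xi_y$ is bounded for $y<0$, we have $\xi_y(-\infty)=0$. Therefore
\[
|\xi_y(y)|\le\int_{-\infty}^y\frac{\mathcal F}V,\qquad \mathcal F(y):=\frac\varkappa2\int e^{-\varkappa|y-y'|}|\xi(y')|\,\dif p(y').
\]
If $\varkappa>0$, then $u_*=0$, and \eqref{inner} gives $\xi(-\infty)=0$. It follows that
\[
\int|\xi|\,\dif p\le\int a|\xi_y|\,\dif y\le\int\frac{V-1}V\mathcal F\,\dif y<\int\mathcal F\,\dif y=\int|\xi|\,\dif p,
\]
which is absurd. So $\varkappa=0$, $\xi$ is a nonzero constant, and \eqref{inner} becomes
\begin{equation}\label{ustar}
u_*=-(z+\tfrac12)\xi\ne0 .
\end{equation}
In particular, $k$ converges to a positive limit.

\emph{Step 6. The limit outside the layer.} Take weak limits in the variable $x$. Then $\psi=\xi\nabla\Delta^{-1}\delta_0+\psi^\sharp$ with $\psi^\sharp\in H^1$. So $\psi_2$ is continuous, and \eqref{ustar} gives
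\begin{equation}\label{jump}
\psi_1(0+)=-z\xi,\qquad \psi_1(0-)=-(z+1)\xi .
\end{equation}
Also $\ddiv\psi^\sharp=-\beta P$. With $N=i\mu\omega$, equation \eqref{mo} becomes
\[
z\mathbf 1_{x>0}\psi_1=-P'-kN,\qquad z\mathbf 1_{x>0}\,i\psi_2=kP+N'.
\]
Thus $P,N\in H^1$. On $x<0$ we get $-P=N=\Theta e^{kx}$ for a constant $\Theta$. There $(\partial_x+k)(\psi_1+i\psi_2)=-P+N/\mu$, so
\[
\psi_1(0-)+i\psi_2(0)=\frac{1+\mu^{-1}}{2k}\Theta .
\]
On $x>0$ we get $P''=\kappa_1^2P$ and $N''=\kappa_2^2N$, where
\[
\kappa_1^2=k^2+\frac{z^2}{z+\gamma},\qquad \kappa_2^2=k^2+\frac z\mu .
\]
If $\Theta=0$, then $P=\omega=0$ and $\psi^\sharp=0$, contrary to \eqref{ustar}. So $\Theta\ne0$, and $P=-\Theta e^{-\kappa_1x}$, $N=\Theta e^{-\kappa_2x}$ with $\re\kappa_j>0$. Consequently
\[
z\psi_1(0+)=-(k+\kappa_1)\Theta,\qquad iz\psi_2(0)=-(k+\kappa_2)\Theta,
\]
and $z\ne0$. Combining these relations with \eqref{jump} gives
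\begin{equation}\label{disp}
\frac{1+\mu^{-1}}{2k}z+\Big(1+\frac1z\Big)(k+\kappa_1)+k+\kappa_2=0 .
\end{equation}
Now $\im\kappa_1^2=(|z|^2+2\gamma\re z)|z+\gamma|^{-2}\im z$. So $\kappa_1$ and $z$ lie in the same closed quadrant, and $\re(\kappa_1/z)\ge0$. The left side of \eqref{disp} thus has real part at least $2k$. This contradiction proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{th2}}
By Lemma \ref{lprof}, $E_0\le\eps_0$ for small $\tau$. By \eqref{main}, \eqref{shift} and \eqref{wt}, the following bounds hold uniformly in the shifted frame:
\[
w^\tau\in L^\infty(H^3),\qquad \nabla w^\tau,\ w_t^\tau\in L^2(H^2),\qquad Q^\tau\in L^2(H^3),\qquad \dot X^\tau\in L^2\cap L^\infty .
\]
The Aubin-Lions lemma gives a sequence along which $w^\tau$ converges in $C_{loc}([0,\infty);H^2_{loc})$, $X^\tau$ converges locally uniformly, and $Q^\tau$, $\dot X^\tau$ converge weakly. The term
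\[
\tau\cL Q^\tau=\tau\partial_t(\rho Q^\tau)+\tau\textstyle\sum_j\partial_j(\rho\tilde u_jQ^\tau)
\]
tends to zero in distributions. So the limit solves \eqref{pert} with $\tau=0$, which is the classical system. Estimate \eqref{main} passes to the limit by lower semicontinuity. Condition \eqref{phase} persists, and therefore so does \eqref{shift}. Finally, \eqref{decay} follows as in Section 3. \qed

\section{Proof of Theorem \ref{th3}}
We use the units of Section 2 with no shift, and constants may depend on $\tau$. We build a Gaussian beam, in the manner of \cite{Ral}, along a ray that stays inside the shock layer.

\emph{Step 1. A trapped ray.} Let $e$ be the density in \eqref{eid}, evaluated on the profile. After a linear change of unknown $W\mapsto\tilde W$ with $|\tilde W|^2=2e/U$, the system $\mathbb LW=0$ becomes
\[
\tilde W_t+\sum_j\mathcal A_j(x_1)\partial_j\tilde W+\mathcal B(x_1)\tilde W=0,
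\]
with $\mathcal A_j$ real and symmetric. Put $c_\tau^2=c^2(U)+1/\tau$, which exceeds both $1$ and $\mu/\tau$. The matrix $\mathcal M=\xi\mathcal A_1+\mathcal A_2$ has the simple eigenvalue
\[
\omega(x_1,\xi)=U\big(\xi+c_\tau\sqrt{1+\xi^2}\big).
\]
In the original unknowns, its eigenvector is
\begin{equation}\label{ev}
\Phi=1,\qquad \Psi=-c_\tau n,\qquad \Sigma=\tau^{-1}\bS(n\otimes n),\qquad n=\frac{(\xi,1,0)}{\sqrt{1+\xi^2}} .
\end{equation}
We have $\omega_\xi=0$ when $c_\tau n_1=-1$, and then $\omega^2=U^2(c_\tau^2-1)$. The derivative of this expression with respect to $U$ is $U\big(2(1/\tau-1)-(\gamma-1)c^2\big)$, which vanishes at $U=v_*$. By \eqref{unst}, $h(v_*)>0$, so $v_*=U(x_*)$ for some $x_*$. Hence $\omega$ has a critical point $(x_*,\xi_*)$. Let $\omega_*$ be the critical value, and $r$ the real unit eigenvector of $\mathcal M$ there.

\emph{Step 2. The growth rate.} The linearized system satisfies
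\[
\frac{\dif}{\dif t}\frac12\|\tilde W\|^2=\int\tilde W^T(\tfrac12\mathcal A_1'-\mathcal B)\tilde W .
\]
By \eqref{eid} and \eqref{LL}, the integrand equals $\frac12(c^2(U))'\Phi^2-\Sigma:\bS^{-1}\Sigma$ plus a multiple of $\Psi_1-\Phi$. At the critical point, the vector \eqref{ev} has $\Psi_1=\Phi$, $e=c_\tau^2$ and $\Sigma:\bS^{-1}\Sigma=\tau^{-2}$. There we also have $\frac12(\gamma+1)c^2=D/\tau$, so $\frac12(c^2(U))'=\kappa/\tau$ by \eqref{ids}. Therefore
\[
\theta:=r^T(\tfrac12\mathcal A_1'-\mathcal B)(x_*)\,r=\frac{\tau h(v_*)-v_*}{2\tau^2c_\tau^2}>0 .
\]

\emph{Step 3. The beam.} Let $k\in\frac{2\pi}\ell\mathbb N$, $s=\sqrt k(x_1-x_*)$ and $D_s=-i\partial_s$. We look for
\[
\tilde W_k=k^{1/4}e^{ik(\xi_*x_1+x_2-\omega_*t)}\big(w_0+k^{-1/2}w_1+k^{-1}w_2\big)(t,s).
\]
With all matrices evaluated at the critical point, put
\[
\mathcal M_1=s\,\partial_1\mathcal M+\mathcal A_1D_s,\qquad \mathcal M_2=\tfrac12s^2\partial_1^2\mathcal M+s\mathcal A_1'D_s .
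\]
Let $\mathcal G$ be the inverse of $\mathcal M-\omega_*$ on $r^\perp$, with $\mathcal Gr=0$. The terms of order $k$ vanish if $w_0=a(t,s)r$. Since the point is critical, $r^T\mathcal M_1r=0$. So the terms of order $k^{1/2}$ vanish if $w_1=-\mathcal G\mathcal M_1w_0$. The terms of order one are removed by a choice of $w_2$, provided that
\[
a_t+i\,r^T(\mathcal M_2-\mathcal M_1\mathcal G\mathcal M_1)r\,a+r^T\mathcal Br\,a=0 .
\]
This equation has the form $a_t+i\mathcal Oa=\theta a$, where $\mathcal O$ is a real linear combination of $s^2$, $D_s^2$ and $sD_s+D_ss$. Such an operator generates a unitary group that preserves the Schwartz class \cite[Chapter 4]{Fol}.

Fix a nonzero Schwartz function $a(0,\cdot)$. Let $W_k=(\Phi_k,\Psi_k,\Sigma_k)$ be the real part of the beam, in the original unknowns. For each $T$ and all large $k$,
\begin{equation}\label{beam}
\sup_{[0,T]}\|\mathbb LW_k\|\le C_Tk^{-1/2},\qquad \|W_k(0)\|_{H^j}\le Ck^j\ \ (j\le3),\qquad \|\Phi_k(T)\|\ge C^{-1}e^{\theta T},
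\end{equation}
where $C$ is independent of $T$.

\emph{Step 4. The nonlinear solution.} Let $W=(\phi,\psi,Q)$ be the perturbation with initial value $\epsilon'k^{-3}W_k(0)$, where $\epsilon'$ is a small fixed multiple of $\epsilon$. Then $E_0\le\epsilon$. While $\|W\|_{W^{1,\infty}}\le\frac12$ and $t\le T$, Theorem \ref{local} gives $\|W\|\le C_Tk^{-3}$ and $\|W\|_{H^3}\le C_T$. Hence
\[
\|W\|_{W^{1,\infty}}\le C\|W\|_{H^{11/4}}\le C_Tk^{-1/4},
\]
and for large $k$ the solution exists on $[0,T]$. Moreover, $\|\mathbb LW\|\le C\|W\|_{W^{1,\infty}}\|W\|\le C_Tk^{-13/4}$. The linear energy estimate and \eqref{beam} give
\[
\|W(T)-\epsilon'k^{-3}W_k(T)\|\le C_Tk^{-13/4}.
\]
Projecting onto the modes $e^{\pm ikx_2}$, we find
\[
\|\partial_2^3\phi(T)\|\ge C^{-1}\epsilon'e^{\theta T}-C_Tk^{-1/4}.
\]
Choosing first $T$ and then $k$ large proves the theorem. \qed

\end{document}
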